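\documentclass[11pt, a4paper]{amsart}

\usepackage{amssymb, amsmath, mathtools}
\usepackage{tikz-cd}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[left=3cm, right=3cm, top=2.8cm, bottom=2.8cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
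\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\BPn}{BP\langle n\rangle}
\newcommand{\Bl}{\mathrm{Bl}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\logHH}{logHH}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}

\title[Blow-ups of ring spectra and residue sequences]{Blow-ups of ring spectra and residue sequences for logarithmic topological Hochschild homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

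\begin{abstract}
We construct blow-ups of ring spectra along perfect centers and prove a residue sequence for them, for every finitary localizing invariant. For the truncated Brown--Peterson spectra, this solves a problem of Binda, Lundemo, Park, and {\O}stv{\ae}r. For $\BPn$, $ko$, $ku$, and $tmf$, the blow-ups come from Adams filtrations and are as commutative as the rings themselves. The $K$-theory of the complement of the center maps multiplicatively to the logarithmic topological cyclic homology of the blow-up. For the $p$-completed rings, this trace is a $p$-adic isomorphism in positive degrees.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be a complete discrete valuation ring with residue field $k$ and fraction field $F$. The work of Hesselholt--Madsen \cite{HM03} on the $K$-theory of local fields starts from a cofiber sequence of cyclotomic spectra
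\begin{equation}\label{eq:HM}
\THH(k)\to \THH(A)\to \THH(A|F).
\end{equation}
The third term is a ring, and it receives a multiplicative trace from $K(F)$ that is compatible with Quillen's localization sequence.

On the side of $K$-theory, this picture extends to ring spectra of every chromatic height. Suppose that $R$ is a connective ring spectrum and that $k$ is a regular quotient of $\pi_0R$ which is perfect as an $R$-module. The argument of Barwick--Lawson \cite{BL14} gives a cofiber sequence
\begin{equation}\label{eq:BL}
K(k)\to K(R)\to K(L_kR),
\end{equation}
where $L_kR$ is the finite localization of $R$ away from $k$. The logarithmic $\THH$ of Rognes--Sagave--Schlichtkrull \cite{Rog09}, \cite{RSS15} supplies an analogue of \eqref{eq:HM} when $k$ is cut out by one equation. This excludes the center $\bF_p$ at every positive height, and the center $\bZ_p$ from height two on.

For smooth schemes, Binda--Lundemo--Park--{\O}stv{\ae}r showed that in higher codimension the third term is the log Hochschild homology of a blow-up \cite[Theorem 9.5]{BLPO}. In \cite[Remark 9.8]{BLPO} they ask for a blow-up of $\BPn$ that fits into a residue sequence in log $\THH$, and for the relation of that sequence to $K$-theory. Our first main result answers both questions.

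\begin{theorem}[Theorem \ref{thm:trace} and Corollary \ref{cor:examples}]\label{thm:main}
Let $R$ be the $p$-completion of $ko$, $ku$, $\ell$, or $tmf$ and put $m=\infty$, or let $R$ be the $p$-completion of a Hahn--Wilson form of $\BPn$ and put $m=3$. Let $k$ be $\bZ_p$ or $\bF_p$. There is a blow-up $(\Bl,E)$ of $\Spec R$ along $\Spec k$, defined by an $\bE_m$-filtration of $R$, with the following properties.
\begin{enumerate}
\item There is a cofiber sequence of cyclotomic spectra
\[
\THH(k)\to\THH(R)\to\THH(\Bl,E).
\]
The first map is the transfer, and the second is a map of cyclotomic $\bE_{m-1}$-rings.
\item The cyclotomic traces of $k$ and $R$ extend to a map of cofiber sequences
\[
\begin{tikzcd}[row sep=small]
K(k)\ar[r]\ar[d]&K(R)\ar[r]\ar[d]&K(L_kR)\ar[d]\\
\TC(k)\ar[r]&\TC(R)\ar[r]&\TC(\Bl,E)
\end{tikzcd}
\]
whose right-hand square is a square of $\bE_{m-1}$-rings. After $p$-completion, the right vertical map is an isomorphism on $\pi_i$ for $i\geq1$.
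\end{enumerate}
\end{theorem}

For $k=\bF_p$, the ring $L_kR$ is the finite chromatic localization $L_n^fR$, where $n$ is the height of $R$. Thus the theorem describes $K(L_n^f\BPn)$ and $K(L_2^ftmf)$, products included, in the way that \eqref{eq:HM} describes $K(\mathbb{Q}_p)$.

\begin{remark}
Blumberg--Mandell \cite{BM20} extend \eqref{eq:HM} to $ku$ and $\ell$, with center $\pi_0$, by means of Waldhausen categories. For log structures on one generator, cyclotomic residue sequences are studied by Rognes--Sagave--Schlichtkrull \cite{RSS25} and Lundemo \cite{Lun}; see \cite{ABM} and \cite{Zha26} for log $\THH$ of $\BPn$. In higher codimension, the closest results are those of \cite{BLPO} and Park \cite{Par24}. They concern schemes and rely on logarithmic motivic homotopy theory. We use neither motives nor a Thom isomorphism.
\end{remark}

\subsection{Blow-ups from filtrations}
A classical blow-up is the Proj of a Rees algebra, and we take this as the definition. A \emph{Rees algebra} for a map of ring spectra $R\to k$ is a multiplicative descending filtration $\cR$ of $R$ with $\gr^0\cR=k$, such that $k$ is perfect as a filtered $\cR$-module. Sheaves on the blow-up are filtered $\cR$-modules modulo those built from $k$. They are the modules over a $\bZ$-filtered ring $\cL$. This is the noncommutative Proj of Artin--Zhang \cite{AZ94}, and it allows weighted blow-ups.

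Every map $R\to k$ of $\bE_1$-rings with $k$ perfect over $R$ has a Rees algebra (Proposition \ref{prop:adic}). To preserve commutativity we use the d\'ecalage of an Adams tower, as in \cite{GIKR}, \cite{Pst23}, and \cite{HW22}. The Adams spectral sequence then plays the role of the deformation to the normal cone.

\subsection{Residue sequences for localizing invariants}
In Section \ref{sec:expansions} we extend each finitary localizing invariant $H$ to an invariant $H^{\log}$ of filtered rings, and we set $H(\Bl,E)=H^{\log}(\cL)$. The construction is modeled on Li's expanded degenerations \cite{Li01}.

\begin{theorem}[Corollary \ref{cor:H}]\label{thm:general}
Let $R\to k$ be a map of $\bE_1$-rings such that $k$ is a perfect $R$-module, and let $(\Bl,E)$ be the blow-up defined by any Rees algebra $\cR$. For every finitary localizing invariant $H$, there is a cofiber sequence
\[
H(k)\xrightarrow{\mathrm{transfer}}H(R)\to H(\Bl,E),
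\]
natural in $H$. If $\cR$ is an $\bE_m$-algebra and $H$ is lax symmetric monoidal, the second map is a map of $\bE_{m-1}$-algebras.
\end{theorem}

There is no smoothness, noetherian, or connectivity hypothesis. The notation agrees with the established one. We show that $\HH(\Bl,E)$ is the zeroth stage of the filtered Hochschild homology of $\cL$, and that for classical blow-ups this is the log Hochschild homology of \cite{Rog09} and \cite{BLPO}. See Propositions \ref{prop:classical} and \ref{prop:compare}.

The idea of the proof is as follows. The kernel of the localization $\cR\to\cL$ is the category of modules over the filtered Koszul dual $B=\End_\cR(k)$. The ring $\cR$ lives in weights $\geq0$, and Koszul duality reverses weights, so $B$ lives in weights $\leq0$. On either kind of filtered ring, a logarithmic invariant sees only the zeroth stage. This stage is $R$ for $\cR$, and $k$ for $B$. The residue sequence is therefore an ordinary localization sequence of filtered categories.

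\subsection{What is not proved}
The center must be perfect, so we say nothing about $\bS\to\bZ$ or $MU\to\bZ$. We treat affine $\Spec R$ with trivial log structure, whereas \cite[Theorem 9.5]{BLPO} also allows a boundary. A blow-up is defined here by its category of sheaves, and we do not claim that it is a spectral scheme. Finally, the two models of $\THH(\Bl,E)$ are shown to agree as rings and as cyclotomic spectra, but we do not prove that they agree as cyclotomic rings. Theorem \ref{thm:main} does not need this.

\subsection{Notation and conventions}
We fix an $\bE_\infty$-ring $\Lambda$. A \emph{ring} is an $\bE_1$-$\Lambda$-algebra, and modules are right modules. Hochschild homology is relative to $\Lambda$, so $\HH=\THH$ if $\Lambda=\bS$. Categories are $\infty$-categories, tensor products are derived, and $\map$ denotes a mapping spectrum. Cyclotomic spectra and $\TC$ are those of \cite{NS18}, and $K$ is nonconnective $K$-theory.

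A \emph{finitary localizing invariant} is a functor from small idempotent complete $\Lambda$-linear stable categories to a presentable stable category that preserves filtered colimits and takes exact sequences to cofiber sequences. Examples are $K$, $\HH$, and, for $\Lambda=\bS$, $\THH$ with values in cyclotomic spectra. We write $H(R)$ for $H(\Perf R)$.

\section{Filtered rings and their blow-ups}\label{sec:filtered}

\subsection{Filtered modules}
Let $\cV=\Fun(\bZ^{\mathrm{op}},\Mod_\Lambda)$ with the Day convolution. An object $X$ has stages $\Fil^wX$ and graded pieces $\gr^wX=\Fil^wX/\Fil^{w+1}X$. Its twists are defined by $\Fil^wX(a)=\Fil^{w-a}X$. For a $\Lambda$-module $N$, the object $N(a)$ equals $N$ in stages $w\leq a$ and zero in the other stages. We have
\[
\map(\Lambda(a),X)=\Fil^aX,\qquad \Lambda(a)\otimes\Lambda(b)=\Lambda(a+b).
\]
The underlying module $X^u$ is the colimit of the stages. The functor $(-)^u$ is symmetric monoidal, and its right adjoint $c$ sends $N$ to the constant filtration. A \emph{filtered ring} is an $\bE_1$-algebra in $\cV$.

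\begin{definition}
Let $\cV_{\geq a}$ be the full subcategory of those $X$ with $\gr^wX=0$ for $w<a$. Let $\cV_{\leq0}$ be the full subcategory of those $X$ with $\Fil^wX=0$ for $w>0$. A filtered ring is \emph{one-sided} if it lies in $\cV_{\geq0}$ or in $\cV_{\leq0}$.
\end{definition}

\begin{lemma}\label{lem:onesided}
\begin{enumerate}
\item As localizing subcategories, $\cV_{\geq a}$ is generated by the $\Lambda(w)$ with $w\geq a$, and $\cV_{\leq0}$ by those with $w\leq0$. In particular, $\cV_{\geq a}\otimes\cV_{\geq b}\subset\cV_{\geq a+b}$.
\item The functor $\Fil^0$ is symmetric monoidal on $\cV_{\geq0}$ and on $\cV_{\leq0}$.
\item On $\cV_{\geq0}$, the functor $\gr^0$ is a symmetric monoidal left adjoint of $N\mapsto N(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each subcategory is closed under colimits and contains the listed compact objects, which detect its zero object. This proves (1). The functor $\Fil^0$ is lax symmetric monoidal and preserves colimits, so (2) can be checked on these generators, where it is clear. For $X\in\cV_{\geq0}$, the quotient map $X\to(\gr^0X)(0)$ has its fiber in $\cV_{\geq1}$. By (1), this subcategory is a tensor ideal of $\cV_{\geq0}$, and its objects have no nonzero maps to any $N(0)$. This proves (3).
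\end{proof}

\subsection{Localizations and excisive squares}
By a \emph{base} we mean a presentably symmetric monoidal $\Lambda$-linear stable category $\cW$ that has a compact unit and is generated by invertible objects. Both $\Mod_\Lambda$ and $\cV$ are bases. For an algebra $A$ in $\cW$, let $\Mod(A)$ be the category of $A$-modules in $\cW$, and let $\Perf(A)$ be the subcategory of compact, or \emph{perfect}, objects.

The right adjoint of a $\cW$-linear functor commutes with tensoring by invertible objects, so it is $\cW$-linear whenever it preserves colimits. Hence \cite[Proposition 4.8.5.8]{HA} gives the following form of Morita theory. If $\cC$ is a presentable $\cV$-linear category generated by the twists of a compact object $P$, then
\begin{equation}\label{eq:morita}
\cC\simeq\Mod(\End(P)),\qquad\text{where}\quad \Fil^w\End(P)=\map(P(w),P).
\end{equation}

\begin{definition}
A map $A\to A'$ of algebras in $\cW$ is a \emph{localization} if restriction of scalars is fully faithful and the kernel of $\Mod(A)\to\Mod(A')$ is generated by perfect modules. A commutative square of algebras is \emph{excisive} if its vertical maps are localizations and extension of scalars along its top map identifies the two kernels.
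\end{definition}

By the theorem of Neeman and Thomason, a localization gives an exact sequence on compact objects. So localizing invariants take excisive squares to cartesian squares.

\begin{lemma}\label{lem:basechange}
A symmetric monoidal colimit preserving functor of bases $\cW\to\cW'$ preserves localizations and excisive squares. It replaces a kernel $\cT$ by $\cT\otimes_\cW\cW'$.
\end{lemma}

\begin{proof}
The functors $i\colon\cT\to\Mod(A)$ and $q\colon\Mod(A)\to\Mod(A')$ preserve compact generators. Their right adjoints $i^r$ and $q^r$ therefore preserve colimits and are $\cW$-linear. The unit of $(i,i^r)$ and the counit of $(q,q^r)$ are invertible, and $ii^r\to\mathrm{id}\to q^rq$ is a cofiber sequence. These properties survive $-\otimes_\cW\cW'$, and so does the generation of the kernel by perfect modules.
\end{proof}

\subsection{Rees algebras}
Let $\cR$ be a filtered ring in $\cV_{\geq0}$, and put $R=\Fil^0\cR=\cR^u$ and $k=\gr^0\cR$. Lemma \ref{lem:onesided}(3) gives a map of filtered rings $\cR\to k(0)$.

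\begin{definition}\label{def:blowup}
We call $\cR$ a \emph{Rees algebra} for $R\to k$ if $k(0)$ is a perfect $\cR$-module. In this case, let $\cT\subset\Mod(\cR)$ be the localizing subcategory generated by the $k(w)$ for $w\in\bZ$, and let $q$ be the quotient functor. The \emph{blow-up} $(\Bl,E)$ is given by the $\cV$-linear category $\Mod(\cR)/\cT$, and its \emph{coordinate ring} is the filtered ring $\cL=\End(q\cR)$.
\end{definition}

The $\cV$-linear structure records the exceptional divisor $E$. Sheaves on $E$ are graded modules over $\gr\cL$, and sheaves on its complement are modules over $\cL^u$. If $k$ is a perfect $R$-module, we write $R\to L_kR$ for the localization whose kernel is generated by $k$.

\begin{proposition}\label{prop:blowup}
Let $\cR$ be a Rees algebra for $R\to k$.
\begin{enumerate}
\item The map $\cR\to\cL$ is a localization with kernel $\cT$.
\item The $R$-module $k$ is perfect, and $\cL^u\simeq L_kR$.
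\item If $\cR$ is an $\bE_m$-algebra, then $\cR\to\cL$ is a map of $\bE_m$-algebras.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\cT$ is generated by compact objects, the twists of $q\cR$ are compact generators of the quotient. So (1) follows from \eqref{eq:morita}. Applying Lemma \ref{lem:basechange} to $(-)^u$ gives (2).

For (3), we may assume $m\geq2$. The category $\Mod(\cR)$ is $\bE_{m-1}$-monoidal over $\cV$ and is generated by the twists of its unit. Thus $\cT$ is a two-sided tensor ideal and $q$ is $\bE_{m-1}$-monoidal. Now pass to the endomorphisms of the units \cite[\S4.8.5]{HA}.
\end{proof}

\begin{example}\label{ex:classical}
Let $f_1,\dots,f_r$ be a regular sequence in a discrete commutative $\Lambda$-algebra $R$, generating the ideal $I$. Let $\cR$ be the $I$-adic filtration, and write $X_i\in\Fil^1\cR$ for the class of $f_i$. Then $\Mod(\cR)$ is the derived category of graded modules over the extended Rees algebra
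\[
R[\tau,X_1,\dots,X_r]/(\tau X_i-f_i),
\]
and $k(0)$ is the Koszul complex on the $X_i$. So $\cR$ is a Rees algebra, and $\cT$ consists of the complexes supported on $X_1=\dots=X_r=0$. The quotient is the derived category of quasi-coherent sheaves on the usual blow-up. With $X_S=\prod_{i\in S}X_i$, we have
\begin{equation}\label{eq:cech}
\cL\simeq\lim_{\emptyset\neq S\subset\{1,\dots,r\}}\cR[X_S^{-1}],
\qquad
\Fil^w\cL\simeq R\Gamma(\Bl,\cO(-wE)).
\end{equation}
\end{example}

\section{Existence of Rees algebras}\label{sec:existence}

\subsection{The adic filtration}
We begin with the associative case, where there is no obstruction.

\begin{proposition}\label{prop:adic}
A map of rings $R\to k$ has a Rees algebra if and only if $k$ is a perfect $R$-module.
\end{proposition}

\begin{proof}
Necessity is Proposition \ref{prop:blowup}(2). For the converse, consider the functor
\[
\Alg(\cV_{\geq0})\to\Fun(\Delta^1,\Alg(\Mod_\Lambda)),\qquad A\mapsto(\Fil^0A\to\gr^0A).
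\]
It preserves limits and sifted colimits, so it has a left adjoint. Let $\cR$ be the value of the left adjoint on $R\to k$, and put $I=\fib(R\to k)$. We claim that the unit of the adjunction is an equivalence, and that multiplication induces an equivalence
\begin{equation}\label{eq:adic}
I(1)\otimes_{R(0)}\cR\to\fib(\cR\to k(0)).
\end{equation}
The map lifts uniquely to the fiber because $\Fil^1k(0)=0$.

The functor $(R\to k)\mapsto(R,I)$ to pairs of $\Lambda$-modules is conservative and preserves limits and sifted colimits. Its left adjoint sends $(V,W)$ to the map of free algebras $\Free(V\oplus W)\to\Free(V)$. Hence every map of rings is a sifted colimit of these. Both claims are stable under sifted colimits, so we may assume that $R\to k$ has this form.

By adjunction, $\cR=\Free(V(0)\oplus W(1))$, and the first claim follows from Lemma \ref{lem:onesided}. Splitting each word at its first letter in $W$ gives $I\simeq\Free(V)\otimes W\otimes R$, and identifies both sides of \eqref{eq:adic} with $\Free(V)(0)\otimes W(1)\otimes\cR$. This proves the claims.

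If $k$ is perfect over $R$, then so is $I$, and \eqref{eq:adic} shows that $k(0)$ is perfect over $\cR$.
\end{proof}

\subsection{Adams filtrations}
For the rest of this section, $\Lambda=\bS$. Let $T\to C$ be a map of connective $\bE_\infty$-rings that is surjective on $\pi_0$. For a $T$-module $N$, define a filtered spectrum $\nu N$ by
\[
\Fil^w\nu N=\fib\bigl(N\to\Tot\tau_{<w}(C^{\otimes\bullet+1}\otimes N)\bigr),
\]
with tensor products over $T$. Equivalently, $\nu N$ is the pullback of
\[
c(N)\to c\bigl(\Tot(C^{\otimes\bullet+1}\otimes N)\bigr)\leftarrow\Tot\tau_{\geq*}(C^{\otimes\bullet+1}\otimes N).
\]
The Whitehead tower is lax symmetric monoidal, so the second description makes $\nu$ lax symmetric monoidal.

Call a cofiber sequence $N'\to N\to N''$ \emph{$C$-exact} if $\pi_*(C^{\otimes j}\otimes N')\to\pi_*(C^{\otimes j}\otimes N)$ is injective for all $j\geq1$. Let $R$ be a $T$-algebra. The \emph{$C$-finite} $R$-modules form the smallest class that contains $R$, is closed under shifts, and contains the third term of a $C$-exact sequence of $R$-modules whenever it contains two terms.

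\begin{proposition}\label{prop:adams}
Let $R$ be a connective $\bE_m$-$T$-algebra and put $k=\pi_0(C\otimes_TR)$. If $k$ is $C$-finite, then the $\bE_m$-algebra $\nu R$ is a Rees algebra for $R\to k$.
\end{proposition}

\begin{proof}
By connectivity, $\Fil^w\nu R=R$ for $w\leq0$. The cosimplicial ring $\pi_0(C^{\otimes\bullet+1}\otimes R)$ is constant with value $k$, so $\gr^0\nu R=k$. Since $k$ is a $C$-module, the augmented cosimplicial object $k\to C^{\otimes\bullet+1}\otimes k$ is split. It stays split after truncation, so $\nu k=k(0)$. The map $\nu R\to\nu k$ is the identity on $\gr^0$, and hence it is the map of Lemma \ref{lem:onesided}(3).

We have $\nu(N[d])=(\nu N)(d)[d]$. Truncation preserves a cofiber sequence that is short exact on homotopy groups, so $\nu$ takes $C$-exact sequences to cofiber sequences. Thus $\nu$ takes $C$-finite modules to perfect $\nu R$-modules.
\end{proof}

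\begin{theorem}\label{thm:existence}
In each of the following cases, $R\to k$ has a Rees algebra that is an $\bE_m$-algebra.
\begin{enumerate}
\item $R$ is an $\bE_m$-ring with $m\geq2$, $k=\pi_0R$, and $\pi_*R=k[x_1,\dots,x_r]$ with the $x_i$ in positive even degrees.
\item $R$ is the $p$-completion of $ko$ or $tmf$, $k=\bZ_p$, and $m=\infty$.
\item $R$ is a connective $\bE_\infty$-ring, $\pi_0R$ is local with residue field $k$, the $R$-module $k$ is perfect, and $m=\infty$.
\item $R$ is the $p$-completion of one of the $\bE_3$-$MU$-algebra forms of $\BPn$ constructed in \cite{HW22}, $k=\bF_p$, and $m=3$.
\end{enumerate}
\end{theorem}

\begin{proof}
In each case we choose $T\to C$ and verify that $k$ is $C$-finite.

(1) Take $T=C=\bS$. Let $N_i=R/(x_1,\dots,x_i)$. Multiplication by $x_i$ is injective on $\pi_*N_{i-1}$, so the sequences $N_{i-1}[|x_i|]\to N_{i-1}\to N_i$ are $C$-exact. The last quotient is $k$.

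(2) Take $T=\bS$ and $C=MU$. There is a finite $p$-local complex $V$ with even cells such that the $R$-module $R\otimes V$ underlies an $\bE_\infty$-$R$-algebra $R'$ whose homotopy ring is polynomial over $\bZ_p$ on even generators. For $ko$ at $p=2$, this is Wood's theorem, with $R'$ the completion of $ku$. For $tmf$ at $p=2$ and $p=3$, it is proved in \cite{Mat16}, with $R'$ the completion of $tmf_1(3)$ and of $tmf_1(2)$. In the remaining cases $V$ is the sphere.

The cell filtration of $V$ splits after tensoring with $MU$, so $R'$ is $C$-finite. Since $R'$ is complex orientable, $\pi_*(MU^{\otimes j}\otimes R')$ is free over $\pi_*R'$. Hence the sequences in (1), formed over $R'$, are $C$-exact, and $\bZ_p$ is $C$-finite.

(3) Take $T=R$ and $C=k$. We show that every perfect $R$-module $N$ is $C$-finite, by induction on $\dim_k\pi_*(k\otimes_RN)$. If $N\neq0$, its lowest nonzero homotopy group $\pi_dN$ is finitely generated. By Nakayama's lemma, some map $R[d]\to N$ is nonzero after tensoring with $k$. It is then split injective, because $k$ is a field. The resulting cofiber sequence is $C$-exact, and its third term has smaller dimension.

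(4) Take $T=\bS$ and $C=\bF_p$. We have $\pi_*R=\bZ_p[v_1,\dots,v_n]$, where the $v_i$ come from $\pi_*BP$. They have zero image in $H_*(R;\bF_p)$, and so does $v_0=p$. Put $N_{-1}=R$ and $N_i=R/(v_0,\dots,v_i)$. Since $v_i$ acts by zero on $H_*(N_{i-1};\bF_p)$, the sequences $N_{i-1}\to N_i\to N_{i-1}[|v_i|+1]$ are $C$-exact. The last quotient is $N_n=\bF_p$.
\end{proof}

\begin{remark}
In case (4), the homotopy groups of $\gr\nu R$ form the classical Adams $E_2$-term $\bF_p[v_0,\dots,v_n]$, with $v_i$ in weight $2p^i-1$. One may therefore picture $E$ as a weighted projective $n$-space over $\bF_p$, with one coordinate for each chromatic height. This description is not used below.
\end{remark}

\section{Logarithmic invariants and the residue sequence}\label{sec:residue}

\begin{definition}
A \emph{logarithmic invariant} is a functor $F$ from filtered rings to a stable category with the following properties.
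\begin{enumerate}
\item[(L1)] $F(0)=0$, and $F$ takes excisive squares to cartesian squares.
\item[(L2)] If $A$ is one-sided, then $F((\Fil^0A)(0))\to F(A)$ is an equivalence.
\end{enumerate}
For a ring $S$, we put $F_0(S)=F(S(0))$.
\end{definition}

The square formed by the projections from $A\times A'$ and the maps to $0$ is excisive, so $F$ preserves finite products. The constant filtration $c(S)$ lies in $\cV_{\geq0}$, so $F_0(S)\simeq F(c(S))$.

Suppose that $R\to k$ is a map of rings with $k$ perfect over $R$. Left multiplication gives a ring map $R\times k\to\End_R(R\oplus k)$, and hence a map
\begin{equation}\label{eq:transfer}
F_0(R)\oplus F_0(k)\to F_0(\End_R(R\oplus k)).
\end{equation}
Its first component is an equivalence, as the proof below will show. The \emph{transfer} $F_0(k)\to F_0(R)$ is the second component followed by the inverse of the first. If $F_0$ comes from a localizing invariant, Morita theory identifies this with the map induced by the restriction functor $\Perf(k)\to\Perf(R)$.

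\subsection{The Koszul dual of a Rees algebra}
Fix a Rees algebra $\cR$ for $R\to k$, and put $B=\End_\cR(k(0))$. Left multiplication gives a map of filtered rings $k(0)\to B$.

\begin{lemma}\label{lem:koszul}
The filtered ring $B$ lies in $\cV_{\leq0}$, and $k\to\Fil^0B$ is an equivalence.
\end{lemma}

\begin{proof}
Let $N$ be an $\cR$-module that lies in $\cV_{\geq1}$. The bar resolution gives
\[
\map_\cR(N,k(0))\simeq\Tot\map_\cV(N\otimes\cR^{\otimes\bullet},k(0)).
\]
Every $N\otimes\cR^{\otimes j}$ lies in $\cV_{\geq1}$, and $\Fil^wk(0)=0$ for $w\geq1$. So the right-hand side vanishes by Lemma \ref{lem:onesided}(1).

Taking $N=k(w)$ gives $\Fil^wB=0$ for $w\geq1$. Taking $N=\fib(\cR\to k(0))$ shows that
\[
\Fil^0B=\map_\cR(k(0),k(0))\to\map_\cR(\cR,k(0))=k
\]
is an equivalence. It is a left inverse of $k\to\Fil^0B$.
\end{proof}

\begin{theorem}[Residue sequence]\label{thm:residue}
Let $\cR$ be a Rees algebra for $R\to k$, and let $\cL$ be the coordinate ring of its blow-up. For every logarithmic invariant $F$, there is a cofiber sequence
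\[
F_0(k)\xrightarrow{\mathrm{transfer}}F_0(R)\to F(\cL),
\]
natural in $F$. The second map is induced by $R(0)\to\cR\to\cL$.
\end{theorem}

\begin{proof}
Put $D=\End_\cR(\cR\oplus k(0))$. By \eqref{eq:morita}, we have $\Mod(D)\simeq\Mod(\cR)$ and $\Mod(B)\simeq\cT$. Under these equivalences, extension of scalars along the diagonal map $\cR\times B\to D$ is the direct sum functor $\Mod(\cR)\times\cT\to\Mod(\cR)$. The quotient functor $q$ kills $k(0)$. It therefore induces a ring map $D\to\cL$, along which extension of scalars is $q$. We obtain commutative squares
\begin{equation}\label{eq:squares}
\begin{tikzcd}[row sep=small]
\cR\times B\ar[r]\ar[d]&D\ar[d]\\
B\ar[r]&0
\end{tikzcd}
\qquad\qquad
\begin{tikzcd}[row sep=small]
\cR\times B\ar[r]\ar[d]&D\ar[d]\\
\cR\ar[r]&\cL.
\end{tikzcd}
\end{equation}
Both are excisive. The vertical kernels are $\Mod(\cR)$ in the first square and $\cT$ in the second. By (L1), the first square shows that $F(\cR)\to F(D)$ is an equivalence, and the second gives a cofiber sequence
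\begin{equation}\label{eq:filteredseq}
F(B)\to F(D)\to F(\cL).
\end{equation}
By (L2) and Lemma \ref{lem:koszul}, the maps $F_0(R)\to F(\cR)$ and $F_0(k)\to F(B)$ are equivalences. This gives the cofiber sequence and identifies its second map.

It remains to identify the first map. Since $\cR\oplus k(0)$ is perfect, we have $D^u=\End_R(R\oplus k)$. We also have $\Mod(c(S))\simeq\Mod(S)$ for every ring $S$. So the squares \eqref{eq:squares} stay excisive after applying $c((-)^u)$, by Lemma \ref{lem:basechange}. In particular, $F(c(R))\to F(c(D^u))$ is an equivalence, and this is the first component of \eqref{eq:transfer}. The map $F(\cR)\to F(c(R))$ is an equivalence by (L2), and hence so is $F(D)\to F(c(D^u))$. Finally, the composite
\[
R(0)\times k(0)\to\cR\times B\to D\to c(D^u)
\]
induces \eqref{eq:transfer}. Thus the first map is the transfer. All the maps come from a diagram of filtered rings that does not depend on $F$, which proves naturality.
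\end{proof}

\begin{corollary}\label{cor:independent}
As an object under $F_0(R)$, the value $F(\cL)$ depends only on $F_0$ and on the map $R\to k$. A map of logarithmic invariants that is an equivalence on all $S(0)$ is an equivalence on $\cL$. \qed
\end{corollary}

\section{Logarithmic Hochschild homology of filtered rings}\label{sec:HH}

\subsection{Filtered Hochschild homology}\label{subsec:traces}
We recall from \cite[\S\S2--4]{HSS17} the Hochschild homology $\HH(\cD/\cW)\in\cW$ of a small category $\cD$ that is linear over the compact objects $\cW^\omega$ of a base. It is the trace of the identity of $\cD$. It is symmetric monoidal in $\cD$, commutes with change of base, and takes exact sequences to cofiber sequences \cite[Theorem 3.4]{HSS17}. For $\cD=\Perf(A)$, it is the cyclic bar construction of $A$ in $\cW$. For a filtered ring $A$, we denote this object of $\cV$ by $\HH(A)$.

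If $\Lambda=\bS$, then $\Fil^0\THH(A)$ is naturally a cyclotomic spectrum. Indeed, $\Fil^0$ is the initial exact lax symmetric monoidal functor from $\cV$ to spectra \cite[\S6]{Nik16}. This gives a Tate diagonal $\Fil^0X\to(\Fil^0X^{\otimes p})^{tC_p}$, to which the construction of \cite[\S\S III.2--III.3]{NS18} applies. It is the weight zero part of the filtered cyclotomic structure of \cite[Appendix A]{AMMN}. For $A=S(0)$, one recovers the usual structure on $\THH(S)$.

\begin{proposition}\label{prop:HHlog}
The functor $A\mapsto\Fil^0\HH(A)$ is a logarithmic invariant that extends $\HH$. If $\Lambda=\bS$, the same holds with values in cyclotomic spectra.
\end{proposition}

\begin{proof}
The forgetful functor from cyclotomic spectra is exact and conservative, so it suffices to prove the first statement. Property (L1) holds because $\HH(-/\cV)$ is localizing. For (L2), the functor $\Fil^0$ preserves colimits, so by Lemma \ref{lem:onesided}(2) it commutes with the cyclic bar construction of a one-sided ring.
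\end{proof}

\begin{remark}
The category $\cV$ is the category of sheaves on the Artin fan $[\mathbb{A}^1/\mathbb{G}_m]$, and $\Fil^0$ is the global sections functor. Thus $\Fil^0\HH$ follows the approach to log Hochschild homology of Olsson \cite{Ols} and Hablicsek--Herr--Leonardi \cite{HHL}. See also \cite{Sta26}.
\end{remark}

\subsection{Comparison with Rognes' definition}
Let $G$ be an abelian group with a surjection $\deg\colon G\to\bZ$. Put $G_{\geq w}=\{g:\deg g\geq w\}$ and $M=G_{\geq0}$. The modules $\Lambda[G_{\geq w}]$ form a filtered $\bE_\infty$-ring. For a commutative $\Lambda[M]$-algebra $A$, we define
\[
A_*=A(0)\otimes_{\Lambda[M](0)}\Lambda[G_{\geq*}].
\]
Rognes' log Hochschild homology \cite{Rog09} is
\[
\logHH(A,M)=\HH(A)\otimes_{\Lambda[B^{\mathrm{cy}}M]}\Lambda[B^{\mathrm{rep}}M],
\qquad B^{\mathrm{rep}}M=M\times_GB^{\mathrm{cy}}G.
\]
For discrete $\Lambda$, it agrees with the definition of \cite{BLPO} by \cite[Proposition 1.4]{BLPO}.

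\begin{lemma}\label{lem:rognes}
There is a natural equivalence $\Fil^0\HH(A_*)\simeq\logHH(A,M)$.
\end{lemma}

\begin{proof}
Hochschild homology is symmetric monoidal and preserves geometric realizations. Hence
\[
\Fil^0\HH(A_*)\simeq\HH(A)\otimes_{\HH(\Lambda[M])}\Fil^0\HH(\Lambda[G_{\geq*}]).
\]
The filtered set $G_{\geq*}$ is a disjoint union of representable objects, one of weight $\deg g$ for each $g\in G$. So the zeroth stage of its $(j+1)$-fold Day convolution is
\[
\{(g_0,\dots,g_j)\in G^{j+1}:\deg(g_0\cdots g_j)\geq0\}.
\]
These sets form the cyclic subset $B^{\mathrm{rep}}M$ of $B^{\mathrm{cy}}G$. Applying $\Lambda[-]$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:classical}
In Example \ref{ex:classical}, $\Fil^0\HH(\cL)$ is the log Hochschild homology of the usual blow-up, with the log structure generated by the local equations of $E$.
\end{proposition}

\begin{proof}
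Let $\Spec A$ be an affine open subset of the blow-up on which the ideal $\cJ$ of $E$ is principal. Let $G$ be the group of pairs $(w,g)$ with $w\in\bZ$ and $g$ a generator of $\cJ^{w}$. Then $M$ is a chart for the log structure, and it is functorial in the open subset. Each $G_{\geq w}$ is a free $M$-set of rank one, so $A_*=(\cJ^w)_{w\in\bZ}$. For the standard open subset $D_+(X_S)$, this filtered ring is $\cR[X_S^{-1}]$. By Lemma \ref{lem:rognes} and Zariski descent, the log Hochschild homology of the blow-up is
\[
\lim_S\Fil^0\HH(\cR[X_S^{-1}]).
\]
For an idempotent commutative $\cR$-algebra $\cR'$, we have $\HH(\cR')\simeq\cR'\otimes_\cR\HH(\cR)$. Apply this to $\cL$ and to each $\cR[X_S^{-1}]$. The limit \eqref{eq:cech} is finite, so the displayed limit is $\Fil^0\HH(\cL)$.
\end{proof}

\section{Logarithmic extensions of localizing invariants}\label{sec:expansions}

To obtain a multiplicative trace, we need a construction that applies to $K$-theory and $\THH$ alike.

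\subsection{Expansions}
The partially ordered groups $\bZ^{[n]}=\bZ^{n+1}$ of functions on $[n]=\{0,\dots,n\}$ form a simplicial object. Its underlying simplicial set is contractible. Let $\cV_n=\Fun((\bZ^{[n]})^{\mathrm{op}},\Mod_\Lambda)$ with the Day convolution. Left Kan extension makes $\cV_\bullet$ a simplicial base with $\cV_0=\cV$.

For a filtered ring $A$, let $A_n$ be its image in $\cV_n$ under the degeneracy. Geometrically, we replace the equation of the divisor by a product $x_0\cdots x_n$. The value of $A_n$ at $v\in\bZ^{[n]}$ is $\Fil^{\max(v)}A$. So $\Perf(A_n)$ is generated by free modules $A_n(v)$, and
\begin{equation}\label{eq:homs}
\map(A_n(u),A_n(v))=\Fil^{\max(u-v)}A.
\end{equation}

\begin{definition}
For a finitary localizing invariant $H$ and a filtered ring $A$, let
\[
H^{\log}(A)=\bigl|H(\Perf A_\bullet)\bigr|.
\]
For a blow-up with coordinate ring $\cL$, we put $H(\Bl,E)=H^{\log}(\cL)$. We also put $\TC(\Bl,E)=\TC(\THH(\Bl,E))$.
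\end{definition}

Suppose that $H$ is lax symmetric monoidal, with values in a presentably symmetric monoidal category. Then $H^{\log}$ is lax symmetric monoidal too, since $A\mapsto\Perf(A_\bullet)$ is so and $\Delta^{\mathrm{op}}$ is sifted.

\begin{lemma}\label{lem:directed}
Suppose that $\cD$ is generated as a thick subcategory by thick subcategories $\cD_i$, indexed by a partially ordered set, and that $\map(\cD_i,\cD_j)=0$ unless $i\geq j$. Then $\bigoplus_iH(\cD_i)\to H(\cD)$ is an equivalence.
\end{lemma}

\begin{proof}
Any finite set of indices has a compatible total order. The corresponding $\cD_i$ form a semiorthogonal decomposition of the subcategory that they generate, and additivity applies. Now take the filtered colimit over the finite sets.
\end{proof}

The decomposition in the next proof is a variant of Orlov's decomposition of a blow-up \cite{Orl92}.

\begin{theorem}\label{thm:Hlog}
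The functor $H^{\log}$ is a logarithmic invariant, and the natural map $H(S)\to H^{\log}(S(0))$ is an equivalence for every ring $S$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:basechange}, each functor $A\mapsto H(\Perf A_n)$ satisfies (L1), and hence so does their realization. It remains to prove that the natural map
\begin{equation}\label{eq:L2}
H(\Fil^0A)\to H^{\log}(A)
\end{equation}
is an equivalence when $A$ is one-sided.

Suppose first that $A\in\cV_{\leq0}$. The spectrum \eqref{eq:homs} vanishes unless $u\leq v$, and it is $\Fil^0A$ for $u=v$. The objects $A_n(v)$ define a map of simplicial objects
\[
H(\Fil^0A)\otimes\bZ^{[\bullet]}_+\to H(\Perf A_\bullet),
\]
which is a levelwise equivalence by Lemma \ref{lem:directed}. Since $\bZ^{[\bullet]}$ is contractible, \eqref{eq:L2} is an equivalence.

Now suppose that $A\in\cV_{\geq0}$, and put $k=\gr^0A$. For $v\in\bZ^{[n]}$, set
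\[
v_{-1}=0,\qquad\mu(v)=\max_{-1\leq i\leq n}v_i,\qquad\delta(v)=v_n-v_{n-1}.
\]
The filtration of $A$ is constant in stages $\leq0$, so we may replace $\max$ by $\mu$ in \eqref{eq:homs}. Write $\Perf(A_{-1})=\Perf(\Fil^0A)$. Repeating the last coordinate defines a fully faithful functor $\Perf(A_{n-1})\to\Perf(A_n)$. Its image is generated by the $A_n(v)$ with $\delta(v)=0$. Let $e$ be the last basis vector of $\bZ^{[n]}$, and put
\[
g(v)=\cofib(A_n(v-e)\to A_n(v)).
\]
Then $\Perf(A_{n-1})$ and the $g(v)$ generate $\Perf(A_n)$. From \eqref{eq:homs} we find
\[
\map(A_n(u),g(v))=
\begin{cases}
\gr^{u_n-v_n}A&\text{if }u_n-v_n=\mu(u-v),\\
0&\text{otherwise.}
\end{cases}
\]
Write $u\succeq v$ in the first case. It means that $u_n-v_n\geq u_i-v_i$ for all $-1\leq i\leq n$, so $\succeq$ is a partial order, and it implies $\delta(u)\geq\delta(v)$. We deduce the following.
\begin{enumerate}
\item If $\delta(u)<\delta(v)$, then $\map(A_n(u),g(v))=0$ and $\map(g(u),g(v))=0$.
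\item If $\delta(u)=\delta(v)$, then $\map(g(u),g(v))\simeq\map(A_n(u),g(v))$. This vanishes unless $u\succeq v$, and it is $k$ for $u=v$.
\item If $\delta(u)\leq\delta(v)$, then $\mu(u-v)=\mu(u-e-v)$, and so $\map(g(u),A_n(v))=0$.
\end{enumerate}
Order the $g(v)$ first by $\delta$ and then by $\succeq$, and place $\Perf(A_{n-1})$ between $\delta=0$ and $\delta=1$. Lemma \ref{lem:directed} gives
\[
H(\Perf A_n)\simeq H(\Perf A_{n-1})\oplus\bigoplus_{v\in\bZ^{[n]}}H(k).
\]

The same decomposition holds for $k(0)$. Extension of scalars along $A\to k(0)$ respects the two decompositions, and by (2) it is an equivalence on the endomorphisms of each $g(v)$. By induction on $n$, the square
\[
\begin{tikzcd}[row sep=small]
H(\Fil^0A)\ar[r]\ar[d]&H(\Perf A_n)\ar[d]\\
H(k)\ar[r]&H(\Perf k(0)_n)
\end{tikzcd}
\]
is cartesian. These squares form a simplicial object whose left column is constant. The realization of the bottom row is an equivalence, since $k(0)\in\cV_{\leq0}$. Hence so is the realization \eqref{eq:L2} of the top row.
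\end{proof}

\begin{corollary}\label{cor:H}
Theorem \ref{thm:general} holds.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:residue} to $H^{\log}$. If $\cR$ is an $\bE_m$-algebra, then $R(0)\to\cL$ is a map of $\bE_{m-1}$-algebras in filtered rings, by Proposition \ref{prop:blowup}(3) and Dunn additivity. A lax symmetric monoidal functor preserves such maps.
\end{proof}

\begin{proposition}\label{prop:compare}
There is a lax symmetric monoidal transformation $\HH^{\log}\to\Fil^0\HH$ that is an equivalence on the coordinate ring $\cL$ of every blow-up. If $\Lambda=\bS$, then $\THH(\Bl,E)$ and $\Fil^0\THH(\cL)$ are also equivalent as cyclotomic spectra under $\THH(R)$.
\end{proposition}

\begin{proof}
For a $\cW^\omega$-linear category $\cD$, the action $\cD\otimes_\Lambda\cW^\omega\to\cD$ is $\cW^\omega$-linear. By the base change property in \S\ref{subsec:traces}, it induces a map
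\[
\HH(\cD)\to\map_\cW(\mathbf{1},\HH(\cD/\cW)).
\]
This map is lax symmetric monoidal in $\cD$ and natural in the pair $(\cW,\cD)$. For the pairs $(\cV_n,\Perf A_n)$, the target is the constant simplicial object $\Fil^0\HH(A)$. Realization gives the transformation. On $S(0)$, its composite with the equivalence $\HH(S)\to\HH^{\log}(S(0))$ is the identity. Both assertions now follow from Proposition \ref{prop:HHlog}, Theorem \ref{thm:Hlog}, and Corollary \ref{cor:independent}.
\end{proof}

\section{Residue sequences and algebraic \texorpdfstring{$K$}{K}-theory}\label{sec:trace}

In this section, $\Lambda=\bS$. The map $\cL\to c(\cL^u)$ induces a map
\[
j^*\colon K(\Bl,E)\to K^{\log}(c(L_kR))\simeq K(L_kR),
\]
which is restriction to the complement of $E$.

\begin{proposition}\label{prop:devissage}
Suppose that $R$ is connective and that $k$ is a regular noetherian commutative quotient of $\pi_0R$. For every Rees algebra for $R\to k$, the map $j^*$ is an equivalence.
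\end{proposition}

\begin{proof}
Take $F=K^{\log}$, and map the sequence \eqref{eq:filteredseq} to the one obtained by applying $c((-)^u)$ to \eqref{eq:squares}. We saw in the proof of Theorem \ref{thm:residue} that the middle map is an equivalence. So it suffices to show that $K(k)\to K(\End_R(k))$ is an equivalence. For this we follow \cite{BL14}.

Let $\mathcal{A}$ be the category of $\pi_0R$-modules with a finite filtration whose quotients are finitely generated $k$-modules. It is a noetherian Serre subcategory of the category of $\pi_0R$-modules. Finitely generated $k$-modules are perfect over $k$. Hence the thick subcategory $\Perf(\End_R(k))\subset\Mod(R)$ generated by $k$ consists of the bounded modules with homotopy groups in $\mathcal{A}$. It has a bounded $t$-structure with heart $\mathcal{A}$, and the restriction functor from $\Perf(k)$ is $t$-exact.

A stable category with a bounded $t$-structure and a noetherian heart has the same nonconnective $K$-theory as its heart, and no negative $K$-groups \cite{Bar15}, \cite{AGH19}. Quillen's d\'evissage theorem \cite[\S5]{Qui73} identifies the $K$-theories of the two hearts.
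\end{proof}

Write $K^{\inf}$ for the fiber of the cyclotomic trace.

\begin{theorem}\label{thm:trace}
Let $R\to k$ be as in Proposition \ref{prop:devissage}, and let $(\Bl,E)$ be defined by a Rees algebra that is an $\bE_m$-algebra. There is a map of cofiber sequences
\[
\begin{tikzcd}[row sep=small]
K(k)\ar[r]\ar[d]&K(R)\ar[r]\ar[d]&K(L_kR)\ar[d]\\
\TC(k)\ar[r]&\TC(R)\ar[r]&\TC(\Bl,E),
\end{tikzcd}
\]
in which the first two vertical maps are the cyclotomic traces. The right-hand square is a square of $\bE_{m-1}$-rings. The fiber of the right vertical map is the cofiber of a map $K^{\inf}(k)\to K^{\inf}(\pi_0R)$.
\end{theorem}

\begin{proof}
The cyclotomic trace is lax symmetric monoidal \cite{BGT14}. Hence so is the composite
\[
K^{\log}(A)=|K(\Perf A_\bullet)|\to|\TC(\Perf A_\bullet)|\to\TC(\THH^{\log}(A)).
\]
Since $\TC$ is exact, this is a map of logarithmic invariants. On $S(0)$ it is the cyclotomic trace of $S$. Theorem \ref{thm:residue} gives the diagram with $K(\Bl,E)$ in the upper right corner. By Proposition \ref{prop:devissage}, the map $j^*$ is an equivalence of $\bE_{m-1}$-rings under $K(R)$. For the last assertion, take vertical fibers and use the Dundas--Goodwillie--McCarthy equivalence $K^{\inf}(R)\simeq K^{\inf}(\pi_0R)$ \cite{DGM13}.
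\end{proof}

\begin{corollary}\label{cor:examples}
Theorem \ref{thm:main} holds.
\end{corollary}

\begin{proof}
For $k=\bZ_p$, the Rees algebras are given by parts (1) and (2) of Theorem \ref{thm:existence}. In particular, $\bZ_p$ is a perfect $R$-module, and hence so is $\bF_p$. Parts (3) and (4) then give the Rees algebras for $k=\bF_p$. Corollary \ref{cor:H} and Theorem \ref{thm:trace} prove everything except the range of degrees.

For $S=\bF_p$ and $S=\bZ_p$, the $p$-completed trace identifies $K(S)$ with the connective cover of $\TC(S)$, and $\TC(S)$ is $(-1)$-connective \cite{HM97}. So the $p$-completion of $K^{\inf}(S)$ is concentrated in degree $-2$. By Theorem \ref{thm:trace}, the $p$-completed fiber of $K(L_kR)\to\TC(\Bl,E)$ is concentrated in degrees $-2$ and $-1$.
\end{proof}

\begin{remark}
The rings in Theorem \ref{thm:main} have fp-type $n$ in the sense of \cite{MR99}, where $n=1$ for $ko$, $ku$, and $\ell$, and $n=2$ for $tmf$. That is, $\pi_*(R\otimes V)$ is finite for a finite complex $V$ of type $n+1$. So $R\otimes V$ lies in the thick subcategory generated by $\bF_p$. Conversely, $\bF_p$ is perfect and is a retract of a shift of $\bF_p\otimes V$, so it lies in the thick subcategory generated by $R\otimes V$. This proves that $L_{\bF_p}R\simeq L_n^fR$.
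\end{remark}

\subsection{Comparison with known sequences}
Let $f_1,\dots,f_r$ be a regular sequence in a commutative ring $R$. By Propositions \ref{prop:classical} and \ref{prop:compare}, Theorem \ref{thm:general} specializes to a cofiber sequence
\[
\HH(R/(f_1,\dots,f_r))\to\HH(R)\to\logHH(\Bl,E).
\]
This has the form of the sequence in \cite[Remark 9.7]{BLPO}, where both rings are assumed smooth over a noetherian base. For $r=1$ and $\Lambda=\bS$, it has the form of the sequence in \cite[Example 5.7]{RSS15}.

\begin{remark}
The center need not be discrete. For $R=\BPn$ and $k=BP\langle n-1\rangle$, Proposition \ref{prop:adic} and Theorem \ref{thm:general} give a cofiber sequence
\[
K(BP\langle n-1\rangle)\to K(\BPn)\to K(\Bl,E),
\]
together with a trace to the corresponding sequence in $\TC$. Rognes asked whether there is such a sequence with third term $K(\BPn[v_n^{-1}])$, and the answer is negative for $n\geq2$ \cite{ABG18}. So the residue sequence holds in $K$-theory as well, and it is the comparison $j^*$ with the open complement that fails.
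\end{remark}

\end{document}
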